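\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\p}{\mathfrak p}
\newcommand{\cG}{\mathcal G}
\newcommand{\db}{\bar\partial}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\gr}{\operatorname{gr}}

\title[The Unipotent Hodge Section Conjecture for Constant Curves]{On the Unipotent Hodge Section Conjecture for Constant Curves over Function Fields}
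\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a smooth projective complex curve of genus $g\geq 2$, and let $Y$ be a smooth complex variety. Unipotent variations of real mixed Hodge structure give a fundamental exact sequence for the family $C\times Y\to Y$, and every morphism $Y\to C$ splits it. We show that every non-constant splitting is conjugate to the one defined by a unique morphism. Equivalently, Grothendieck's Hom-conjecture holds, in its outer form, for the real unipotent fundamental group with its Hodge structure. No integral or rational structure is given, and no condition is imposed at a base point or at infinity. We recover the period lattice, and then the Abel--Jacobi curve, from the singularities of a real analytic function whose expansion at the origin is a Hodge invariant. As an application, we obtain a Torelli theorem with real coefficients for unpointed curves.
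\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $C$ be a smooth connected projective curve of genus $g\geq 2$. When $C$ is defined over a field $K$ finitely generated over $\mathbb Q$, Grothendieck's section conjecture \cite{Gro97} predicts that $C(K)$ is the set of conjugacy classes of splittings of the fundamental exact sequence of $C$. If $K$ is the function field of a variety $Y$ and $C$ is constant, the non-constant points of $C(K)$ are the dominant maps $Y\to C$. The corresponding part of the conjecture is the Hom-conjecture, which Mochizuki \cite{Moc99} proved, even for geometrically pro-$p$ fundamental groups.

The unipotent completion of the fundamental group is a much coarser object, since it is a Lie algebra over a field and contains no lattice. It is nevertheless expected to detect points. This expectation underlies the method of Kim \cite{Kim09}, and is formulated as a conjecture over $\mathbb Q$ in \cite{BDCKW18}. We consider the Hodge-theoretic form of the problem, in which the ground field is $\CC$ and Galois actions are replaced by mixed Hodge structures (see \cite{Ara10} for this analogy).

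For a smooth complex variety $Y$ with base point $y$, let $U(Y)=U(Y,y)$ be the pro-unipotent completion of $\pi_1(Y,y)$ over $\RR$. By the work of Morgan \cite{Mor78} and Hain \cite{Hai87b}, its Lie algebra $\p(Y)$ has a real mixed Hodge structure $(W,F)$. The classical reconstruction theorem in this setting uses the integral structure as well.

\begin{theorem}[Hain \cite{Hai87a}, Pulte \cite{Pul88}]
Let $(C,x)$ and $(C',x')$ be pointed smooth projective curves, and let $I$ and $I'$ be the augmentation ideals of their fundamental group rings. If there is a ring isomorphism $\ZZ\pi_1(C,x)/I^3\to\ZZ\pi_1(C',x')/I'^3$ respecting the mixed Hodge structures, then $C\cong C'$.
\end{theorem}

Here the curve is recovered from its polarized Jacobian. With real coefficients this is impossible, because the real Hodge structure $H^1(C,\RR)$ depends only on $g$.

Let $\cG_Y$ be the Tannaka group of the category of admissible unipotent variations of real mixed Hodge structure on $Y$, and let $\cG$ be that of a point. Hain and Zucker \cite{HZ87} showed that $\cG_Y=U(Y)\rtimes\cG$. The constant curve $C\times Y\to Y$ therefore has a fundamental exact sequence
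\begin{equation}\label{eq:fes}
1\longrightarrow U(C)\longrightarrow \cG_{C\times Y}\longrightarrow\cG_Y\longrightarrow 1 .
\end{equation}
A section of \eqref{eq:fes} is the same as a homomorphism $\cG_Y\to\cG_C$ over $\cG$. We call it \emph{constant} if this homomorphism is trivial on $U(Y)$. Our first main theorem describes all other sections.

\begin{maintheorem}\label{thmA}
Let $Y$ be a smooth connected quasi-projective complex variety. The natural map
\[
\{\text{non-constant morphisms }Y\to C\}\longrightarrow
\{\text{non-constant sections of \eqref{eq:fes}}\}/U(C)(\RR)
\]
is a bijection.
\end{maintheorem}

Constant sections have to be excluded, since they are classified by the infinite-dimensional space $U(C)(\RR)\backslash U(C)(\CC)/F^0$. This is also a difficulty in the proof. A section of \eqref{eq:fes} is not known in advance to specialize, at any point of $Y$, to a section coming from a point of $C$. We must therefore work without base points.

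For $w\in U(C)(\CC)$, let $\p(C)^w$ be the Lie algebra $\p(C)$ with the filtrations $W$ and $\Ad(w)^{-1}F$. This is again a real mixed Hodge structure, as $\Ad(w)$ is trivial on $\gr^W$.

\begin{definition}
A homomorphism of real pro-unipotent groups $\phi\colon U(Y)\to U(C)$ is \emph{outer Hodge} if it induces a morphism of mixed Hodge structures $\p(Y)\to\p(C)^w$ for some $w\in U(C)(\CC)$.
\end{definition}

Theorem~\ref{thmA} is a consequence of the following form of the Hom-conjecture.

\begin{maintheorem}\label{thmB}
Every non-trivial outer Hodge homomorphism $U(Y)\to U(C)$ is conjugate under $U(C)(\RR)$ to $f_*$ for a unique non-constant morphism $f\colon Y\to C$.
\end{maintheorem}

The main case is that of a projective curve $Y=D$. For holomorphic $1$-forms $b$ and $c$ on a curve $X$, let $m_X(b,c)$ be the squared $L^2$-distance from $\bar c$ to the image of the operator $\db+\bar b$. We show that outer Hodge homomorphisms preserve the expansion of $m_X$ at $b=0$, up to a scalar. Now $m_X$ is real analytic in $b$ away from the lattice of characters of the Jacobian. At a lattice point its limit depends on the direction of approach, and this dependence gives the absolute values of the Fourier coefficients of the curve, viewed as a current on its Jacobian. The phases are lost, as they must be without a base point. We show that the absolute values still force the image of $D$ in the Jacobian of $C$ to have minimal class, and conclude by Matsusaka's criterion.

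When $Y$ is not projective, we also need to know that sections are unramified at infinity. This is our third result.

\begin{maintheorem}\label{thmC}
For every $w\in U(C)(\CC)$, the only real element of $W_{-2}\cap F^{-1}$ in $\p(C)^w$ is zero.
\end{maintheorem}

Several ingredients have well-known antecedents. The twisted de Rham complexes below are those of Green and Lazarsfeld \cite{GL91}. Goncharov \cite{Gon19} described the real mixed Hodge structure on $\p(C)$ by integrals of Green functions, and the coefficients of our series are integrals of this kind. Fourier series over the period lattice appear in Levin's construction of polylogarithmic currents \cite{Lev00}. The positivity used for Theorem~\ref{thmC} is that of the Green pairing which defines the invariant of Kawazumi \cite{Kaw08} and Zhang \cite{Zha10}.

\begin{remark}
We treat constant projective curves only. The Hodge-theoretic problem for non-isotrivial families and for affine targets, and the arithmetic conjecture of \cite{BDCKW18}, are not settled here.
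\end{remark}

\subsection*{Outline}
In Section~\ref{sec:twisted} we translate outer Hodge homomorphisms into maps on twisted cohomology. In Section~\ref{sec:relation} we construct a relation between twisted forms, and deduce from it both the invariance of our series and Theorem~\ref{thmC}. In Section~\ref{sec:fourier} we continue the series analytically and reconstruct a morphism of curves. In Section~\ref{sec:proofs} we prove Theorems~\ref{thmA} and~\ref{thmB} and give two applications.

\subsection*{Notation and Conventions}
Varieties are smooth, connected and quasi-projective over $\CC$. Mixed Hodge structures are real, and are allowed to be pro- or ind-objects. The letters $X$ and $D$ denote projective curves. We write $A^n$ and $A^{p,q}$ for the smooth complex forms on $X$, and $H_X=H^0(X,\Omega^1_X)$, with inner product $\langle b,c\rangle=i\int_X b\wedge\bar c$. On $A^{0,1}$ we use the norm $\|\beta\|^2=i\int_X\bar\beta\wedge\beta$. We identify $H^1(X,\CC)$ with the harmonic $1$-forms. The harmonic projection is denoted by $\Pi$; it preserves types, and is applied coefficientwise to power series. An outer Hodge homomorphism $\phi$ induces a morphism of Hodge structures on $H^1$, denoted by $\phi^*$.

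\section{Fundamental Groups and Twisted Cohomology}\label{sec:twisted}

\subsection{Recollections on the unipotent fundamental group}\label{sec:recall}
We use the following facts from \cite{Hai87a,Hai87b,HZ87}.
\begin{enumerate}
\item The mixed Hodge structure on $\p(Y,y)$ is functorial and compatible with the bracket. If $Y$ is projective, $W$ is the lower central series. In that case $\mathcal O(U(Y))\otimes\CC$ is the ring of homotopy-invariant iterated integrals, with $W$ given by length and $F$ by the number of holomorphic differentials.
\item The torsor of paths between two points of $Y$ has a complex point in $F^0$. Hence a change of base point changes $F$ by an element of $\Ad U(Y)(\CC)$. It follows that the notion of an outer Hodge homomorphism is independent of base points, and that a morphism $f\colon Y\to C$ defines such a homomorphism $f_*$ up to conjugacy.
\item If $\gamma$ is a loop around a boundary component of a normal crossings compactification of $Y$, then $\log\gamma\in W_{-2}\p(Y)$, and some $U(Y)(\CC)$-conjugate of $\log\gamma$ lies in $F^{-1}$. Indeed, $\log\gamma$ has type $(-1,-1)$ for the limit mixed Hodge structure along that component.
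\end{enumerate}

\subsection{Twisted cohomology}
Fix $b\in H_X$. Put $R=\CC[[s,t]]$ and
\[
h=sb+t\bar b,\qquad d_h=d+h\wedge{}=(\partial+sb)+(\db+t\bar b).
\]
Then $d_h^2=0$. For a quotient $S=R/(s^M,t^N)$ with $M,N\geq1$, we write $H^1(X,S)$ for the first cohomology of $(A^\bullet\otimes S,d_h)$. Unless stated otherwise, ``closed'' means $d_h$-closed.

Give $s$ type $(-1,0)$ and $t$ type $(0,-1)$. This defines filtrations $F$ and $\bar F$ on $S$, on the complex, and on $H^1(X,S)$. Explicitly:
\begin{itemize}
\item $F^1H^1(X,S)$ consists of the classes of closed $(1,0)$-forms independent of $s$;
\item $F^0H^1(X,S)$ consists of the classes of closed forms $\zeta+s\vartheta$, where $\zeta$ and $\vartheta$ are independent of $s$, and $\vartheta$ has type $(1,0)$;
\item $\bar F^1H^1(X,S)$ consists of the classes of closed $(0,1)$-forms independent of $t$.
\end{itemize}
Multiplication by a series in $t$ preserves $F$, and multiplication by a series in $s$ preserves $\bar F$.

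The group $U(X)$ acts on $S$ through the character $\chi(\gamma)=\exp\int_\gamma h$. A closed $1$-form $\eta$ defines a function
\[
z_\eta(\gamma)=\sum_{k\geq0}\int_\gamma\underbrace{h\cdots h}_{k}\,\eta
\qquad\text{in }\mathcal O(U(X))\otimes S,
\]
which satisfies the cocycle identity $z(\gamma\gamma')=z(\gamma)+\chi(\gamma)z(\gamma')$. This gives the usual isomorphism
\begin{equation}\label{eq:comparison}
H^1(X,S)\xrightarrow{\ \sim\ }H^1(U(X),S).
\end{equation}
The next lemma is standard (compare \cite{CH89}).

\begin{lemma}\label{lem:comparison}
The isomorphism \eqref{eq:comparison} identifies $F$ and $\bar F$ with the filtrations induced from $\mathcal O(U(X))\otimes S$.
\end{lemma}

\begin{proof}
Let complex conjugation exchange $s$ and $t$, and replace $S$ by the real Hodge structure $S\oplus\bar S$. The twisted complex is then real. Its graded pieces for the weight filtration of $S\oplus\bar S$ are untwisted de Rham complexes tensored with pure Hodge structures. It is thus a mixed Hodge complex, and the source of \eqref{eq:comparison} is a mixed Hodge structure \cite[8.1.9]{Del74}. So is the target, because $\chi$ is a real element of $W_0\cap F^0$, so that cocycles and coboundaries are mixed Hodge substructures. By \S\ref{sec:recall}(1), the map $\eta\mapsto z_\eta$ is real and preserves $W$ and $F$. A bijective morphism of mixed Hodge structures is a filtered isomorphism.
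\end{proof}

\begin{proposition}\label{prop:transport}
Let $\phi\colon U(D)\to U(C)$ be outer Hodge. Twist by $b\in H_C$ on $C$ and by $\phi^*b$ on $D$. There are $S$-linear maps
\[
\Phi\colon H^1(C,S)\longrightarrow H^1(D,S)
\]
which preserve $F$ and $\bar F$, are compatible with the quotient maps between the rings $S$, and equal $\phi^*$ for $S=\CC$.
\end{proposition}

\begin{proof}
Write $\phi^*$ also for the pullback of cocycles. For $w\in U(C)(\CC)$, the cocycle identity gives
\begin{equation}\label{eq:conj}
z(w\gamma w^{-1})=\chi(w)z(\gamma)+(1-\chi(\gamma))z(w).
\end{equation}
So conjugation by $w$ acts on $H^1(C,S)$ as multiplication by $\chi(w)=\exp\big(s\,b(w)+t\,\bar b(w)\big)$. Choose $w$ such that $\Ad(w)\circ\phi$ preserves $F$. As $\phi$ is real, $\Ad(\bar w)\circ\phi$ preserves $\bar F$. By Lemma~\ref{lem:comparison}, $\chi(w)\phi^*$ preserves $F$ and $\chi(\bar w)\phi^*$ preserves $\bar F$. The unit
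\begin{equation}\label{eq:unit}
\varepsilon_w=\exp\big(s\,b(w)+t\,\bar b(\bar w)\big)
\end{equation}
is the product of $\chi(w)$ with a series in $t$, and also of $\chi(\bar w)$ with a series in $s$. We take $\Phi=\varepsilon_w\phi^*$.
\end{proof}

We will often compute modulo $t$, using the following decomposition.

\begin{lemma}\label{lem:decomp}
Every $(d+sb)$-closed form $\zeta\in A^1[[s]]$ can be written as $\sum_{i\geq0}s^i(\zeta_i+s\vartheta_i)$, where $\zeta_i\in A^1$, $\vartheta_i\in A^{1,0}$, and each $\zeta_i+s\vartheta_i$ is $(d+sb)$-closed.
\end{lemma}

\begin{proof}
Let $\zeta_0$ be the constant term of $\zeta$. Then $d\zeta_0=0$ and $b\wedge\zeta_0$ is exact. On a compact curve every exact $2$-form is the differential of a $(1,0)$-form, so $b\wedge\zeta_0=-d\vartheta_0$ with $\vartheta_0\in A^{1,0}$. Since $b\wedge\vartheta_0=0$, the form $\zeta_0+s\vartheta_0$ is $(d+sb)$-closed. Subtract it from $\zeta$, divide by $s$, and repeat.
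\end{proof}

\section{A Relation Between Twisted Forms}\label{sec:relation}

In this section we write one twisted cohomology class in two ways, adapted respectively to $\bar F$ and to $F$. Applying the map $\Phi$ to this relation gives an invariant of outer Hodge homomorphisms. Evaluating it on a Hodge class gives Theorem~\ref{thmC}.

\subsection{Construction of the relation}
Let $b,c\in H_X$, with $b\neq0$ and $\langle b,c\rangle=0$. Consider the operator $L=(\partial+sb)(\db+t\bar b)$ from functions to $2$-forms. By Stokes' theorem,
\begin{equation}\label{eq:stokes}
\int_X Lv=st\int_X v\,b\wedge\bar b .
\end{equation}

\begin{lemma}\label{lem:solve}
There is a unique $u\in A^0[[s,t]]$ with $Lu=s\,b\wedge\bar c$. It is divisible by $s$, and it converges in the Sobolev space $W^{2,2}$ for small $s$ and $t$. Any solution modulo $(s^N,t^N)$ is congruent to $u$ modulo $(s^{N-1},t^{N-1})$.
\end{lemma}

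\begin{proof}
Let $E$ be the space of functions $v$ with $\int v\,b\wedge\bar b=0$, and let $E'$ be the space of $2$-forms of integral zero. By \eqref{eq:stokes}, $L$ maps $E[[s,t]]$ to $E'[[s,t]]$. Its constant term $\partial\db\colon E\to E'$ is an isomorphism, also after completion in $W^{2,2}$ and $L^2$. Since $b\wedge\bar c\in E'$, the Neumann series gives a convergent solution $u\in sE[[s,t]]$. By \eqref{eq:stokes}, a solution modulo $(s^N,t^N)$ has coefficients in $E$ modulo $(s^{N-1},t^{N-1})$, and so agrees with $u$ to that order.
\end{proof}

\begin{definition}
With $u$ as above, we put
\[
\eta=\eta_X(b,c)=\bar c-(\db+t\bar b)u,\qquad \theta=(\partial+sb)u .
\]
\end{definition}

The form $\eta$ has type $(0,1)$, and it is closed by the equation for $u$. The form $\theta$ has type $(1,0)$, and $\bar c+\theta=\eta+d_hu$. Expand
\[
\eta=\sum_{j\geq0}t^j\eta_j(s),\qquad \theta=\sum_{i\geq1}s^i\theta_i(t).
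\]
The closedness of $\eta$ and of $\bar c+\theta$ means that
\[
(\partial+sb)\eta=0,\qquad s\,b\wedge\bar c+(\db+t\bar b)\theta=0 .
\]
Comparing powers of $t$ in the first equation and powers of $s$ in the second, we see that the forms $\eta_j$, the form $\bar c+s\theta_1$, and the forms $\theta_i$ for $i\geq2$ are all closed. Their classes lie in $\bar F^1$, $F^0$ and $F^1$ respectively. In every $H^1(X,S)$ we have
\begin{equation}\label{eq:relation}
\sum_{j\geq0}t^j[\eta_j]=[\bar c+s\theta_1]+\sum_{i\geq2}s^i[\theta_i].
\end{equation}

\subsection{Invariance under outer Hodge homomorphisms}

\begin{theorem}\label{thm:invariance}
Let $\phi\colon U(D)\to U(C)$ be outer Hodge, and let $b,c\in H_C$ be orthogonal. Put $b'=\phi^*b$ and $c'=\phi^*c$, and assume $b'\neq0$. Then $\langle b',c'\rangle=0$, and
\[
\Pi\,\eta_D(b',c')=\phi^*\,\Pi\,\eta_C(b,c).
\]
\end{theorem}

\begin{proof}
Let $S=R/(s^N,t^N)$ with $N\geq2$. We apply the map $\Phi$ of Proposition~\ref{prop:transport} to each term of \eqref{eq:relation}.

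As $\Phi$ preserves $\bar F^1$, we have $\Phi[\eta_j]=[\tilde\eta_j]$ for a closed $(0,1)$-form $\tilde\eta_j$ independent of $t$. We claim that
\begin{equation}\label{eq:harmonicparts}
\Pi\tilde\eta_j\equiv\phi^*\Pi\eta_j\pmod{s^N}.
\end{equation}
Modulo $t$, the $(0,1)$-part of a coboundary is $\db$-exact. Thus $\Pi''[\zeta]=\Pi(\zeta^{0,1})$ is a well-defined $\CC[s]$-linear map on $H^1(X,S/t)$. On a class in $F^0$, its value is the $(0,1)$-component of the image of that class in $H^1(X,\CC)$. Hence $\Pi''\Phi=\phi^*\Pi''$ on $F^0H^1(C,S/t)$. By Lemma~\ref{lem:decomp}, $[\eta_j]$ is a $\CC[s]$-linear combination of such classes modulo $t$. This proves \eqref{eq:harmonicparts}.

For $i\geq2$, the class $\Phi[\theta_i]$ lies in $F^1$, so it is represented by a $(1,0)$-form.

The class $\Phi[\bar c+s\theta_1]$ lies in $F^0$, so it is represented by $\zeta+s\vartheta$, with $\zeta,\vartheta$ independent of $s$ and $\vartheta$ of type $(1,0)$. Reducing modulo $s$ gives $[\zeta]=\Phi[\bar c]$ in $H^1(D,S/s)$. Since $[\bar c]\in\bar F^1H^1(C,S/s)$, this class is represented by an antiholomorphic form independent of $t$. Reducing modulo $t$ shows that this form is $\bar c'$. So $\zeta=\bar c'+(d+t\bar b')v$ for a function $v$ independent of $s$. Subtracting $d_hv$, we obtain
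\[
\Phi[\bar c+s\theta_1]=[\bar c'+s(\vartheta-vb')].
\]

Put $\tilde\eta=\sum t^j\tilde\eta_j$. The image of \eqref{eq:relation} under $\Phi$ now reads $\bar c'+\tilde\theta=\tilde\eta+d_h\tilde u$, for a $(1,0)$-form $\tilde\theta$ and a function $\tilde u$ with coefficients in $S$. Its $(0,1)$-part is
\[
\tilde\eta=\bar c'-(\db+t\bar b')\tilde u .
\]
As $\tilde\eta$ is closed, $L\tilde u=s\,b'\wedge\bar c'$. Integrating and setting $t=0$ gives $\langle b',c'\rangle=0$, by \eqref{eq:stokes}. Lemma~\ref{lem:solve} then shows that $\tilde\eta\equiv\eta_D(b',c')$ modulo $(s^{N-1},t^{N-1})$. We conclude by \eqref{eq:harmonicparts}, as $N$ is arbitrary.
\end{proof}

\begin{corollary}\label{cor:conformal}
If $\phi^*\neq0$, there is a real number $\kappa>0$ with $\langle\phi^*b,\phi^*c\rangle=\kappa\langle b,c\rangle$ for all $b,c\in H_C$. In particular $\phi^*$ is injective.
\end{corollary}

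\begin{proof}
By Theorem~\ref{thm:invariance}, $\phi^*$ preserves orthogonality. So every non-zero vector of $H_C$ is an eigenvector of the composite of $\phi^*$ with its adjoint.
\end{proof}

\subsection{Vanishing of Hodge classes}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $n\in W_{-2}\p(C)$ be real, with $\Ad(w)n\in F^{-1}$. In any mixed Hodge structure $F^{-1}\cap\bar F^{-1}\cap W_{-3}=0$. So it suffices to show that $n$ vanishes in $\gr^W_{-2}\p(C)$, which is the quotient of $\bigwedge^2H_1(C,\RR)$ by the line spanned by the intersection form. Lift the image of $n$ to a real alternating form $Q$ on $H^1(C,\RR)$. It has type $(-1,-1)$. Thus $Q$ vanishes on $H_C\times H_C$, and
\[
Q(b,\bar c)=\int_C Ab\wedge\bar c
\]
for a self-adjoint endomorphism $A$ of $H_C$. We must show that $A$ is a scalar.

Fix $b\neq0$, and define $\ell\colon H^1(C,S)\to S$ by $\ell[z]=\varepsilon_w\,z(\exp n)$, with $\varepsilon_w$ as in \eqref{eq:unit}. This is well defined since $\chi(\exp n)=1$. A cocycle is additive on the commutator subgroup, so $z(\exp n)$ is the derivative of $z$ along $n$. By \eqref{eq:conj}, the argument of Proposition~\ref{prop:transport} gives
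\[
\ell(F^p)\subset F^{p-1}S,\qquad \ell(\bar F^p)\subset\bar F^{p-1}S .
\]

We first compute $\ell$ modulo $t$. For a closed form $\zeta+s\vartheta$ with $\zeta\in A^1$ and $\vartheta\in A^{1,0}$, the identity
\[
z(\gamma\gamma'\gamma^{-1}\gamma'^{-1})=(\chi(\gamma)-1)z(\gamma')-(\chi(\gamma')-1)z(\gamma)
\]
shows that $\ell[\zeta+s\vartheta]\equiv sQ(b,\Pi\zeta)$ modulo $s^2$. The left-hand side lies in $F^{-1}$, so it has degree at most one in $s$, and the congruence is an equality.

Now let $c$ be orthogonal to $b$, and consider \eqref{eq:relation}. By Lemma~\ref{lem:decomp} we have $\ell[\eta_j]\equiv sQ(b,\Pi\eta_j)$ modulo $t$. Since $\ell[\eta_j]\in\bar F^0S$ is independent of $t$, this too is an equality. The conjugate argument gives $\ell[\theta_i]=tQ(\bar b,\Pi\theta_i)$ for $i\geq2$. Finally, $\ell[\bar c+s\theta_1]\in F^{-1}S$. Hence
\begin{equation}\label{eq:linear}
sQ(b,\Pi\eta)-t\sum_{i\geq2}s^iQ(\bar b,\Pi\theta_i)
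\end{equation}
has degree at most one in $s$. Let $u_1$ be the coefficient of $s^1t^0$ in $u$, so that $\partial\db u_1=b\wedge\bar c$. The coefficient of $s^2t$ in \eqref{eq:linear} is $-Q(b,\Pi(u_1\bar b))-Q(\bar b,\Pi(u_1b))$. Its vanishing means that
\begin{equation}\label{eq:green}
\int_C u_1\,\big(Ab\wedge\bar b-b\wedge\overline{Ab}\big)=0 .
\end{equation}

Take $c=Ab-ab$, where $a=\langle Ab,b\rangle/\langle b,b\rangle$ is real. The form $\sigma=b\wedge\bar c-c\wedge\bar b$ is real, and \eqref{eq:green} says that $\int u_1\sigma=0$. The purely imaginary function $v=u_1-\bar u_1$ satisfies $\partial\db v=\sigma$, and therefore $\int v\,\partial\db v=0$. So $v$ is constant and $\sigma=0$. This says that the meromorphic function $c/b$ is real-valued, hence constant. As $\langle b,c\rangle=0$, we get $c=0$. Thus every $b\neq0$ is an eigenvector of $A$, and $A$ is a scalar.
\end{proof}

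\section{From Power Series to Curves in the Jacobian}\label{sec:fourier}

The goal of this section is the following statement.

\begin{theorem}\label{thm:curves}
Let $\phi\colon U(D)\to U(C)$ be outer Hodge, with $\phi^*\neq0$. Then there is a morphism $f\colon D\to C$ with $f^*=\phi^*$ on $H^1$.
\end{theorem}

We fix such a $\phi$, and let $\kappa$ be as in Corollary~\ref{cor:conformal}. We regard $C$ as a curve in its Jacobian $J$, by means of some base point.

\subsection{Analytic continuation}
Let $\Lambda_X\subset H_X$ be the lattice of forms $\lambda$ such that $\bar\lambda-\lambda$ has periods in $2\pi i\ZZ$. It is the character group of the Jacobian of $X$, where $\lambda$ corresponds to $e_\lambda=\exp\int(\bar\lambda-\lambda)$. We restrict $e_\lambda$ to $X$ by an Abel--Jacobi map.

\begin{definition}
For $b\in H_X$, let $P_b$ be the orthogonal projection of the space of $L^2$ forms of type $(0,1)$ onto the orthogonal complement of the image of $\db+\bar b$. For $c\in H_X$, put
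\[
m_X(b,c)=\|P_b\bar c\|^2 .
\]
\end{definition}

By Stokes' theorem, the image of $P_b$ is the kernel of $\partial-b$. If $b\notin\Lambda_X$, the operator $T=\db+\bar b$ defines a non-trivial line bundle of degree zero. Then $T\colon W^{1,2}\to L^2$ is injective with closed image, and $P_b=1-T(T^*T)^{-1}T^*$. So $m_X(b,c)$ is real analytic in $b$ outside $\Lambda_X$.

\begin{proposition}\label{prop:m}
For $b$ outside the discrete set $\Sigma=\Lambda_C\cup(\phi^*)^{-1}\Lambda_D$, and for all $c\in H_C$, we have
\[
m_D(\phi^*b,\phi^*c)=\kappa\,m_C(b,c).
\]
\end{proposition}

\begin{proof}
Since $\bar b=(\db+\bar b)1$, both sides depend only on $c$ modulo $\CC b$. So we may assume $\langle b,c\rangle=0$. Specialize $\eta_C(b,c)$ at $(s,t)=(-\tau,\tau)$ for a small real $\tau$, using Lemma~\ref{lem:solve}. The result is killed by $\partial-\tau b$, and differs from $\bar c$ by an element of the image of $\db+\tau\bar b$. It is therefore $P_{\tau b}\bar c$, and $m_C(\tau b,c)$ is the inner product of its harmonic part with $\bar c$. The same holds on $D$. Theorem~\ref{thm:invariance} and Corollary~\ref{cor:conformal} now give the equality at $\tau b$ for small $\tau>0$.

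If the open ray through $b$ avoids $\Sigma$, analytic continuation gives the equality along the whole ray. Such $b$ are dense, and the general case follows by continuity.
\end{proof}

\subsection{Singularities at lattice points}
For $\lambda\in\Lambda_X$ and $v,c\in H_X$, define the Fourier coefficient
\[
T^X_\lambda(v,c)=i\int_X e_\lambda\,v\wedge\bar c .
\]
For $\lambda\in H_X\smallsetminus\Lambda_X$, put $T_\lambda^X=0$.

\begin{lemma}\label{lem:limit}
Let $\lambda,c\in H_X$. There is a constant $a$ such that for every non-zero $v\in H_X$,
\[
\lim_{\tau\to0^+}m_X(\lambda+\tau v,c)=a-\frac{|T^X_\lambda(v,c)|^2}{\langle v,v\rangle}.
\]
\end{lemma}

\begin{proof}
For $\lambda\notin\Lambda_X$ this is the continuity of $m_X$. For $\lambda\in\Lambda_X$ we have
\[
\db+\bar\lambda+\tau\bar v=e_\lambda^{-1}\circ(\db+\tau\bar v)\circ e_\lambda ,
\]
so $m_X(\lambda+\tau v,c)=\|P_{\tau v}(e_\lambda\bar c)\|^2$. Let $E\subset W^{1,2}$ be a closed complement to the constants, and consider the operators
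\[
\CC\oplus E\longrightarrow L^2,\qquad (z,u)\longmapsto z\bar v+(\db+\tau\bar v)u .
\]
For $\tau\neq0$ the image is that of $\db+\tau\bar v$. For $\tau=0$ the operator is injective, with closed image $\CC\bar v\oplus\operatorname{im}\db$. The orthogonal projection onto the image is therefore continuous at $\tau=0$. Hence $P_{\tau v}$ tends to the projection onto the antiholomorphic forms orthogonal to $\bar v$. The inner product of $e_\lambda\bar c$ with $\bar v$ is $T_\lambda^X(v,c)$, so the formula holds with $a=\|\Pi(e_\lambda\bar c)\|^2$.
\end{proof}

\begin{proposition}\label{prop:moduli}
For every $\lambda\in H_C$ there is a complex number $\epsilon_\lambda$ of absolute value one such that
\[
T^D_{\phi^*\lambda}(\phi^*v,\phi^*c)=\epsilon_\lambda\,\kappa\,T^C_\lambda(v,c)\qquad\text{for all }v,c\in H_C .
\]
\end{proposition}

\begin{proof}
Fix $\lambda$ and $c$. By Proposition~\ref{prop:m} and Lemma~\ref{lem:limit}, there is a real constant $a$ with
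\[
|T^D_{\phi^*\lambda}(\phi^*v,\phi^*c)|^2-\kappa^2\,|T^C_\lambda(v,c)|^2=a\langle v,v\rangle
\]
for all $v$. Both Fourier coefficients are linear in $v$. As $g\geq2$, each of them vanishes at some non-zero $v$. The first gives $a\leq0$ and the second gives $a\geq0$. So the two sides of the asserted equality, without $\epsilon_\lambda$, are polynomials in $(v,\bar c)$ with the same absolute value. They differ by a constant of absolute value one.
\end{proof}

For a reduced curve $Z\subset J$ and $v\in H_C=H^0(J,\Omega_J^1)$, let $\mu^Z_v$ be the measure on $J$ given by integration of $iv\wedge\bar v$ over $Z$. Thus $T^C_\lambda(v,v)=\int e_\lambda\,d\mu_v^C$ for $\lambda\in\Lambda_C$. We recall that $C$ is invariant under no non-zero translation, since such a translation would preserve the theta divisor.

\begin{corollary}\label{cor:lattice}
We have $\phi^*\Lambda_C\subset\Lambda_D$.
\end{corollary}

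\begin{proof}
If $T_\lambda^C\neq0$, then $\phi^*\lambda\in\Lambda_D$ by Proposition~\ref{prop:moduli}. Suppose that these $\lambda$ generate a proper subgroup of $\Lambda_C$. Then the corresponding characters are all trivial at some non-zero point of $J$. Translation by this point preserves $\mu_v^C$. For $v\neq0$ this measure has support $C$, a contradiction.
\end{proof}

\subsection{Recovering the curve}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
By Corollary~\ref{cor:lattice}, $\phi^*$ comes from a homomorphism of Jacobians. Composing with an Abel--Jacobi map gives $f\colon D\to J$ with $f^*=\phi^*$. Let $Z=f(D)$, let $d$ be the degree of $D\to Z$, and put $\rho=\kappa/d$. It suffices to show that $Z$ is a translate of $C$.

By Corollary~\ref{cor:conformal}, the homology class of $Z$ is $\rho[C]$. By Proposition~\ref{prop:moduli},
\[
\int e_\lambda\,d\mu^Z_v=\epsilon_\lambda\,\rho\int e_\lambda\,d\mu_v^C\qquad\text{for all }\lambda\in\Lambda_C,\ v\in H_C .
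\]
We eliminate the unknown phases with the difference map $\delta\colon J\times J\to J$, $(x,x')\mapsto x-x'$. Multiplying the last identity for $v$ by its conjugate for $v'$, we find that
\begin{equation}\label{eq:auto}
\delta_*(\mu_v^Z\times\mu_{v'}^Z)=\rho^2\,\delta_*(\mu_v^C\times\mu_{v'}^C),
\end{equation}
because the two sides have the same Fourier coefficients.

Give $J$ the flat metric with K\"ahler form $i\sum v_j\wedge\bar v_j$, for an orthonormal basis $(v_j)$ of $H_C$. Then $\mu^Z=\sum_j\mu^Z_{v_j}$ is the area measure of $Z$, of total mass $\rho g$. Let $B(z,r)$ be the ball of radius $r$ about $z$. The ratio $\mu^Z(B(z,r))/\pi r^2$ tends to $1$ at every smooth point of $Z$ as $r\to0$. It is uniformly bounded for small $r$, by Lelong's monotonicity theorem. Dominated convergence gives
\[
\lim_{r\to0}\frac{\delta_*(\mu^Z\times\mu^Z)\big(B(0,r)\big)}{\pi r^2}=\rho g .
\]
For $C$ the same limit is $g$. Summing \eqref{eq:auto} over pairs of basis vectors, we obtain $\rho g=\rho^2g$, so $\rho=1$.

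Thus $Z$ is an irreducible curve of minimal class. By Matsusaka's criterion \cite{Mat59}, $Z$ is smooth and its inclusion identifies its polarized Jacobian with $J$. Up to sign, an isomorphism of polarized Jacobians comes from an isomorphism of curves \cite[Theorem 12.1]{Mil86}. So $Z$ is a translate of $C$ or of $-C$. If $C$ is hyperelliptic, $-C$ is a translate of $C$, and we are done.

Suppose that $C$ is not hyperelliptic and that $Z$ is a translate of $-C$. Then \eqref{eq:auto} becomes
\[
\delta_*(\mu^C_{v'}\times\mu^C_{v})=\delta_*(\mu_v^C\times\mu^C_{v'}).
\]
On $C\times C$ the map $\delta$ is injective off the diagonal, which has measure zero. Hence $\mu^C_{v'}\times\mu^C_v=\mu^C_v\times\mu^C_{v'}$. This forces $|v/v'|$ to be constant on $C$, which is absurd for linearly independent $v$ and $v'$.
\end{proof}

\section{Proofs of the Main Theorems and Applications}\label{sec:proofs}

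\subsection{Homomorphisms}
We first show that an outer Hodge homomorphism is determined by its effect on $H_1$.

\begin{lemma}\label{lem:rigid}
Let $Y$ be projective, let $f\colon Y\to C$ be non-constant, and let $\phi\colon U(Y)\to U(C)$ be outer Hodge with $\phi^*=f^*$. Then $\phi$ is conjugate to $f_*$ under $U(C)(\RR)$.
\end{lemma}

\begin{proof}
Take $f(y)$ as the base point of $C$. Then $f_*\colon\p(Y)\to\p(C)$ and $\phi\colon\p(Y)\to\p(C)^w$ are surjective morphisms of mixed Hodge structures, for a suitable $w$. They agree on $\gr^W\p(Y)$, which is generated by $H_1$. Deligne's splitting of the weight filtration is functorial, so they have the same kernel. Hence $\phi=\psi\circ f_*$ for a real automorphism $\psi$ of $\p(C)$ which is trivial on $\gr^W$. As $f_*$ is strict, $\Ad(w)\circ\psi$ preserves $F$.

The quotient $\mathfrak d=W_{-1}\operatorname{Der}\p(C)/\operatorname{ad}\p(C)$ is a mixed Hodge structure with negative weights. The real derivation $\log\psi$ has the same image in $\mathfrak d$ as $\log(\Ad(w)\circ\psi)\in F^0$. This image lies in $F^0\cap\bar F^0\cap W_{-1}=0$. So $\psi$ is conjugation by a real point.
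\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $\phi$ be non-trivial and outer Hodge, and let $\bar Y$ be a projective normal crossings compactification of $Y$. If $\gamma$ is a loop around a boundary component, then $\phi(\log\gamma)=0$ by \S\ref{sec:recall}(3) and Theorem~\ref{thmC}. These loops normally generate the kernel of $U(Y)\to U(\bar Y)$. So $\phi$ factors through $U(\bar Y)$, and the induced homomorphism is outer Hodge by strictness. We may therefore assume that $Y$ is projective.

A morphism of mixed Hodge structures which vanishes on $\gr^W$ is zero, so $\phi^*\neq0$. Choose a smooth complete intersection curve $D\subset Y$ through $y$, taking $D=Y$ if $\dim Y=1$. The map $\pi_1(D)\to\pi_1(Y)$ is surjective. By Theorem~\ref{thm:curves}, the restriction of $\phi$ to $D$ is induced on $H_1$ by a non-constant morphism $D\to C$. It follows that $\phi$ maps $H_1(Y,\ZZ)$ into $H_1(C,\ZZ)$. Through the Albanese variety of $Y$ we obtain a morphism $f\colon Y\to J$ with $f^*=\phi^*$. After a translation, $f(D)=C$.

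For $v,v'\in H_C$, the cup product $v\cup v'$ vanishes in $H^2(\p(C),\CC)$, since this group injects into $H^2(C,\CC)$. Hence $\phi^*v\cup\phi^*v'=0$ in $H^2(Y,\CC)$, and the holomorphic $2$-form $f^*(v\wedge v')$ is zero. So $f(Y)$ is an irreducible curve, and it equals $C$. By Lemma~\ref{lem:rigid}, $\phi$ is conjugate to $f_*$.

Finally, two non-constant morphisms $Y\to C$ with the same effect on $H^1$ differ by a translation of $J$ preserving $C$. They are therefore equal.
\end{proof}

\subsection{Sections}

\begin{proof}[Proof of Theorem~\ref{thmA}]
A non-constant morphism is surjective on $H_1(-,\RR)$, so it defines a non-constant section. Injectivity follows from the uniqueness in Theorem~\ref{thmB}.

Let $\sigma\colon\cG_Y\to\cG_C$ be a homomorphism over $\cG$ whose restriction $\phi$ to $U(Y)$ is non-trivial. The restriction of $\sigma$ to $\cG\subset\cG_Y$ defines a mixed Hodge structure on $\p(C)$, for which $\phi$ is a morphism. Its filtrations $W$ and $F$ are defined by cocharacters of $\cG_\CC$. Two lifts of a cocharacter to $\cG_C$ are conjugate under the pro-unipotent group $U(C)(\CC)$. Since conjugation preserves $W$, this mixed Hodge structure is $\p(C)^w$ for some $w$. Thus $\phi$ is outer Hodge.

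By Theorem~\ref{thmB}, after conjugating $\sigma$ we may assume that it agrees on $U(Y)$ with the homomorphism $\sigma_f\colon\cG_Y\to\cG_C$ of a non-constant morphism $f$. Both map the normal subgroup $U(Y)$ onto $U(C)$. So for every $\gamma\in\cG_Y$, the element $\sigma(\gamma)\sigma_f(\gamma)^{-1}\in U(C)$ is central. The centre of $U(C)$ is trivial for $g\geq2$ \cite{AK87}, and hence $\sigma=\sigma_f$.
\end{proof}

\subsection{Applications}
Let $K$ be a finitely generated extension of $\CC$. A \emph{Hodge section of $C$ over $K$} is an element of the direct limit, over the smooth models $Y$ of $K$, of the sets of conjugacy classes of sections of \eqref{eq:fes}. Passing to the limit in Theorem~\ref{thmA} gives the following.

\begin{corollary}
The non-constant Hodge sections of $C$ over $K$ are in natural bijection with $C(K)\smallsetminus C(\CC)$.
\end{corollary}

We also obtain a Torelli theorem which requires neither a lattice nor a base point.

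\begin{corollary}
Let $C$ and $D$ be smooth projective curves of genus at least two. The map $f\mapsto f_*$ is a bijection from the isomorphisms $D\to C$ to the conjugacy classes of outer Hodge isomorphisms $U(D)\to U(C)$. In particular, $C$ is hyperelliptic if and only if the automorphism $-1$ of $H_1(C,\RR)$ lifts to an outer Hodge automorphism of $U(C)$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thmB}, an outer Hodge isomorphism comes from a unique non-constant morphism. The two curves have the same genus, so this morphism is an isomorphism by the Riemann--Hurwitz formula. An automorphism of $C$ acting by $-1$ on $H_1$ is an involution with rational quotient, and the hyperelliptic involution does act by $-1$.
\end{proof}

\begin{thebibliography}{BDCKW18}

\bibitem[AK87]{AK87} M.~Asada and M.~Kaneko, \emph{On the automorphism group of some pro-$l$ fundamental groups}, Adv. Stud. Pure Math. 12 (1987), 137--159.

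\bibitem[Ara10]{Ara10} D.~Arapura, \emph{The Hodge theoretic fundamental group and its cohomology}, in The geometry of algebraic cycles, Clay Math. Proc. 9 (2010), 3--22.

\bibitem[BDCKW18]{BDCKW18} J.~Balakrishnan, I.~Dan-Cohen, M.~Kim and S.~Wewers, \emph{A non-abelian conjecture of Tate--Shafarevich type for hyperbolic curves}, Math. Ann. 372 (2018), 369--428.

\bibitem[CH89]{CH89} J.~Carlson and R.~Hain, \emph{Extensions of variations of mixed Hodge structure}, Ast\'erisque 179--180 (1989), 39--65.

\bibitem[Del74]{Del74} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974), 5--77.

\bibitem[GL91]{GL91} M.~Green and R.~Lazarsfeld, \emph{Higher obstructions to deforming cohomology groups of line bundles}, J. Amer. Math. Soc. 4 (1991), 87--103.

\bibitem[Gon19]{Gon19} A.~Goncharov, \emph{Hodge correlators}, J. Reine Angew. Math. 748 (2019), 1--138.

\bibitem[Gro97]{Gro97} A.~Grothendieck, \emph{Brief an G.~Faltings}, in Geometric Galois actions 1, London Math. Soc. Lecture Note Ser. 242 (1997), 49--58.

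\bibitem[Hai87a]{Hai87a} R.~Hain, \emph{The geometry of the mixed Hodge structure on the fundamental group}, Proc. Sympos. Pure Math. 46, Part 2 (1987), 247--282.

\bibitem[Hai87b]{Hai87b} R.~Hain, \emph{The de Rham homotopy theory of complex algebraic varieties I, II}, $K$-Theory 1 (1987), 271--324 and 481--497.

\bibitem[HZ87]{HZ87} R.~Hain and S.~Zucker, \emph{Unipotent variations of mixed Hodge structure}, Invent. Math. 88 (1987), 83--124.

\bibitem[Kaw08]{Kaw08} N.~Kawazumi, \emph{Johnson's homomorphisms and the Arakelov--Green function}, arXiv:0801.4218.

\bibitem[Kim09]{Kim09} M.~Kim, \emph{The unipotent Albanese map and Selmer varieties for curves}, Publ. Res. Inst. Math. Sci. 45 (2009), 89--133.

\bibitem[Lev00]{Lev00} A.~Levin, \emph{Polylogarithmic currents on abelian varieties}, in Regulators in analysis, geometry and number theory, Progr. Math. 171 (2000), 207--229.

\bibitem[Mat59]{Mat59} T.~Matsusaka, \emph{On a characterization of a Jacobian variety}, Mem. Coll. Sci. Univ. Kyoto Ser. A Math. 32 (1959), 1--19.

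\bibitem[Mil86]{Mil86} J.~S. Milne, \emph{Jacobian varieties}, in Arithmetic geometry, Springer, 1986, 167--212.

\bibitem[Moc99]{Moc99} S.~Mochizuki, \emph{The local pro-$p$ anabelian geometry of curves}, Invent. Math. 138 (1999), 319--423.

\bibitem[Mor78]{Mor78} J.~Morgan, \emph{The algebraic topology of smooth algebraic varieties}, Publ. Math. IH\'ES 48 (1978), 137--204.

\bibitem[Pul88]{Pul88} M.~Pulte, \emph{The fundamental group of a Riemann surface: mixed Hodge structures and algebraic cycles}, Duke Math. J. 57 (1988), 721--760.

\bibitem[Zha10]{Zha10} S.-W. Zhang, \emph{Gross--Schoen cycles and dualising sheaves}, Invent. Math. 179 (2010), 1--73.

\end{thebibliography}
\end{document}
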